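\documentclass[11pt,a4paper,reqno]{amsart}
\usepackage[T1]{fontenc}
\usepackage{amsmath,amsthm,amssymb}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\numberwithin{equation}{section}
\newcommand{\R}{\mathbb R}
\newcommand{\pa}{\partial}
\newcommand{\la}{\langle}
\newcommand{\ra}{\rangle}
\newcommand{\cH}{\mathcal H}
\newcommand{\cS}{\mathcal S}
\newcommand{\cP}{\mathcal P}
\newcommand{\cR}{\mathcal R}
\newcommand{\cT}{\mathcal T}
\newcommand{\cN}{\mathcal N}
\newcommand{\Oinf}{O(\tau^\infty)}
\newcommand{\step}[1]{\smallskip\noindent{\bf step #1}}
\DeclareMathOperator{\re}{Re}
\DeclareMathOperator{\im}{Im}
\DeclareMathOperator{\dv}{div}
\DeclareMathOperator{\curl}{curl}

\begin{document}

\title[Finite time blow up for the Zakharov system]{On finite time blow up for the Zakharov system in dimension three and higher}
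\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We consider the Zakharov system
$$i\pa_tu+\Delta u=nu,\quad \pa_t^2n-\Delta n=\Delta|u|^2,\quad x\in\R^d,\quad d\ge3.$$
Let $(P,V)$ be one of the \emph{two} dimensional self similar profiles of Glangetas and Merle. We construct a smooth finite energy solution of the $d$ dimensional problem which blows up in finite time on a sphere of codimension two, with
$$|u(t,x)|\sim\frac1{T-t}P\Big(\frac X{T-t}\Big),\qquad n(t,x)\sim\frac1{(T-t)^2}V\Big(\frac X{T-t}\Big),$$
where $X\in\R^2$ is the position normal to the sphere. For $d=3$ the singular set is a circle, and this settles the question of the existence of finite time blow up in the physical dimension, for both the scalar and the vectorial system. The starting point is a dimensional reduction, as in the work of Merle, Rapha\"el and Szeftel. The planar profile is corrected to all orders, and the remainder is controlled by energy estimates. No information on the stability of the profile is needed.
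\end{abstract}

\maketitle

\section{Introduction}

\subsection{Collapse for the Zakharov system}

The system
\begin{equation}\label{Z}
\left\{\begin{array}{l}
i\pa_tu+\Delta u=nu,\\
\pa_t^2n-\Delta n=\Delta|u|^2,
\end{array}\right.\qquad (t,x)\in\R\times\R^d,
\end{equation}
goes back to Zakharov's work on the collapse of Langmuir waves \cite{Za}. Here $u$ is the complex envelope of the electric field and $n$ is the real fluctuation of the ion density. The sound speed has been scaled to one. The flow is time reversible and conserves the mass $\int|u|^2$ and the energy
$$\int|\nabla u|^2+n|u|^2+\frac12n^2+\frac12\big||\nabla|^{-1}\pa_tn\big|^2.$$
Smooth data generate smooth local solutions \cite{OT,GTV}. We ask whether such a solution can cease to exist in finite time. What is known depends strongly on the dimension.

\medskip
\noindent\emph{Dimension two}. Glangetas and Merle \cite{GM} found a family of exact self similar solutions, which concentrate at the scale $T-t$. Merle \cite{Me2} proved a matching lower bound on the blow up rate. Kishimoto and Maeda \cite{KM} transplanted these solutions to the two dimensional torus, and their asymptotic stability is the subject of the recent work of Ghoul, Liu and Masmoudi \cite{GLM}.

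\medskip
\noindent\emph{Dimension three}. This is the physical case. Formal and numerical arguments predict an isotropic collapse at the scale $(T-t)^{2/3}$, see \cite{LPSSW,SS}, and Masselin \cite{Ma2} solved the corresponding limiting profile equation. Merle \cite{Me1} proved that radial solutions of negative energy blow up in finite \emph{or infinite} time, see also \cite{GNW}. Lower bounds on the rate of a possible finite time singularity are given in \cite{Ma1,CCS}. None of these results produces a finite energy solution with finite lifespan. The existence of one is a long standing problem \cite{Me1,SS}, which to our knowledge has remained open.

\medskip
\noindent\emph{Dimension four}. The system is now energy critical. Krieger and Schmid \cite{KS} constructed finite time blow up solutions which concentrate the Aubin--Talenti ground state. Their mechanism is specific to $d=4$.

\subsection{Dimensional reduction}

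A blow up solution in a lower dimension is also a solution in a higher one, with infinite energy. For the supercritical heat equation, Merle, Rapha\"el and Szeftel \cite{MRS} showed that a lower dimensional \emph{self similar} solution is nevertheless the leading order of a finite energy singularity; see \cite{CMR} for type II blow up. Their scheme has three parts: deform the profile so that it is localized in the extra direction, correct it to an arbitrarily high order, and control the remainder by energy estimates alone. Like them, we start from a lower dimensional self similar solution, here of \eqref{Z}.

To make the energy finite we bend the singular line into a circle. This is the geometry of the ring solutions of the nonlinear Schr\"odinger equation, introduced in \cite{Ra,RS} and used for the three dimensional cubic equation in \cite{HR,Zw}. Those works rest on the stability of the log-log regime. Our approach is closer to \cite{MRSring}, where a high order approximate ring is integrated backwards from the singular time, following \cite{Me0}.

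\subsection{The axisymmetric blow up problem}

We write $x=(x',x_d)\in\R^{d-1}\times\R$ and $r=|x'|$. Given $r_0>0$, let
$$X=(r-r_0,x_d),\qquad \Sigma=\{x\in\R^d:\ X=0\}.$$
Thus $\Sigma$ is a sphere of dimension $d-2$, whose measure we denote by $|\Sigma|$. If $d=3$, let $\vartheta$ be the polar angle of $x'$ and let $k\in\mathbb Z$. If $d\geq4$, we set $k=0$ and $e^{ik\vartheta}=1$. We call $(u,n)$ \emph{$k$-symmetric} if $e^{-ik\vartheta}u$ and $n$ depend on $x$ only through $(r,x_d)$. By uniqueness, the flow preserves this property.

Near $\Sigma$, the $k$-symmetric problem is the planar one with additional curvature terms. We use the following planar profiles.

\begin{proposition}[Self similar profiles, \cite{GM}]\label{propGM}
For all $\omega_0>0$ large enough, there exist real radial functions $P,V\in C^\infty(\R^2)$ with $P>0$ such that
\begin{equation}\label{profile}
\left\{\begin{array}{l}
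-\Delta P+(V+\omega_0)P=0,\\
(y\cdot\nabla+3)(y\cdot\nabla+2)V-\Delta V=\Delta(P^2).
\end{array}\right.
\end{equation}
All derivatives of $P$ decay exponentially, and $|\pa^\alpha V|\lesssim_\alpha(1+|y|)^{-3-|\alpha|}$.
\end{proposition}

In \cite{GM} the frequency is normalized to one and the small parameter is $\omega_0^{-1/2}$; the form \eqref{profile} follows by a dilation. With $\tau=T-t$, the associated planar solution is
$$u=\frac1\tau e^{\frac{i\omega_0}{\tau}-\frac{i|X|^2}{4\tau}}P\Big(\frac X\tau\Big),\qquad n=\frac1{\tau^2}V\Big(\frac X\tau\Big).$$

\subsection{Statement of the result}

We claim that each of these planar singularities is realized along $\Sigma$ by a smooth finite energy solution. We write $H^\infty=\bigcap_sH^s(\R^d)$.

\begin{theorem}[Finite time blow up for $d\ge3$]\label{main}
Let $d\geq3$, $r_0>0$ and $k$ be as above, and let $(\omega_0,P,V)$ be as in Proposition \ref{propGM}. There exist $0<T<+\infty$ and a $k$-symmetric solution of \eqref{Z},
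$$(u,n,\pa_tn)\in C\big([0,T);H^\infty\times H^\infty\times(H^\infty\cap\dot H^{-1})\big),$$
which blows up at time $T$ as follows. With $\tau=T-t$,
\begin{equation}\label{asympt}
u=\frac{e^{i\theta(t)}}{\tau}\Big[e^{ik\vartheta}P\Big(\frac X\tau\Big)+\varepsilon_1\Big],\qquad n=\frac1{\tau^2}\Big[V\Big(\frac X\tau\Big)+\varepsilon_2\Big],
\end{equation}
where $\|\varepsilon_1(t)\|_{L^\infty}+\|\varepsilon_2(t)\|_{L^\infty}\to0$ and $\tau^2\theta'(t)\to\omega_0$ as $t\to T$. Moreover
\begin{equation}\label{rates}
\tau^2\|\nabla u(t)\|^2_{L^2}\to|\Sigma|\,\|\nabla P\|^2_{L^2(\R^2)},\qquad \tau^2\|n(t)\|^2_{L^2}\to|\Sigma|\,\|V\|^2_{L^2(\R^2)}.
\end{equation}
The mass of $u$ is $|\Sigma|\,\|P\|^2_{L^2(\R^2)}$. Outside any neighborhood of $\Sigma$, $u(t)$ tends to zero and $n(t)$ converges, in every $H^s$.
\end{theorem}

The case $k=1$ gives the same answer for the vectorial model.

\begin{corollary}[The vectorial system]\label{corvect}
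For every $\alpha>0$, the system
\begin{equation}\label{ZV}
i\pa_tE+\nabla\dv E-\alpha\curl\curl E=nE,\qquad\pa_t^2n-\Delta n=\Delta|E|^2,
\end{equation}
with $E(t):\R^3\to\mathbb C^3$, has a finite energy $H^\infty$ solution which blows up in finite time on a circle.
\end{corollary}

\noindent\emph{Comments on the result}

\medskip
\noindent\emph{1. Scope}. Since $r_0$ is arbitrary, blow up occurs at every positive value of the mass. Theorem \ref{main} is an existence result. We do not prove that these solutions are stable, nor that every negative energy solution has finite lifespan. The isotropic scenario of \cite{LPSSW} is a different one and is not treated here. The field in Corollary \ref{corvect} is divergence free, so the corollary says nothing about the electrostatic limit $\alpha\to\infty$.

\medskip
\noindent\emph{2. The two time scales}. The potential $n$ has size $\tau^{-2}$, so a direct energy estimate loses a factor $e^{C/\tau}$. This is too much for an expansion in powers of $\tau$. However $n$ evolves at the slower rate $\tau^{-1}$, and $u$ follows the ground state of $-\Delta+n$. A similar adiabatic structure is familiar from the Landau--Pekar equations \cite{LRSS}. We add to the linearized energy a negative Sobolev norm of the density perturbation, which is a slow quantity. The resulting functional is coercive and loses only a fixed power of $\tau$, see Lemma \ref{lemenergy}.

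\medskip
\noindent\emph{3. No spectral assumption}. To beat that power we need an approximate solution of arbitrarily high order. Each order requires the inversion of a nonlocal perturbation of the wave operator on homogeneous functions. We do not locate its resonances. The meromorphic Fredholm theorem shows that they are isolated and of finite order, so they only create powers of $\log\tau$. The only spectral input is that $P>0$.

\medskip
\noindent\emph{4. On the choice of a ring}. In \cite{MRS} the singular line is cut off by a rescaling which amounts to a delay $\varphi(z)$ of the blow up time along the line. Here such a delay would give the phase a second $z$ derivative of size $\varphi''/\tau^2$, and hence a mass flux along the line which is not perturbative. This remark is only heuristic and is not used below.

\subsection*{Notations}

From now on the blow up time is $0$, and
$$\tau=-t>0,\qquad y=\frac X\tau,\qquad \la y\ra=\sqrt{1+|y|^2},\qquad R=\sqrt{t^2+|X|^2}=\tau\la y\ra.$$
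We let $\Box=\pa_t^2-\Delta_X$ be the \emph{planar} wave operator. We write $(f,g)=\int f\bar g$ and $\|f\|^2=(f,f)$, on $\R^2$ or $\R^d$ according to the context. We denote by $\cP$ the space of smooth functions on $\R^2$ each of whose derivatives grows at most polynomially. The function $\chi$ is a smooth cut off, equal to $1$ on $[0,1]$ and to $0$ on $[2,\infty)$. A quantity is $\Oinf$ if it is bounded by $C_J\tau^J$ for every $J$. Constants may depend on $d,k,r_0$ and the profile. Finally
$$\phi_0=\tau^{-1}P(y),\qquad n_0=\tau^{-2}V(y).$$

\section{Approximate solution near the singular sphere}

\subsection{Homogeneous functions}

Let $\Omega=\{(t,X):\ t\le0\}\setminus\{(0,0)\}$. For $\sigma\in\mathbb Z$ we use two spaces.
\begin{itemize}
\item $\cS^\sigma$ consists of the finite sums $\sum_\ell\tau^\sigma(\log\tau)^\ell f_\ell(y)$, with $f_\ell$ in the Schwartz class.
\item $\cH^\sigma$ consists of the $h\in C^\infty(\Omega)$ with $(t\pa_t+X\cdot\nabla_X-\sigma)^Lh=0$ for some $L$.
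\end{itemize}
Integrating along rays, $h\in\cH^\sigma$ is a finite sum $\sum_\ell R^\sigma(\log R)^\ell h_\ell((t,X)/R)$ with $h_\ell$ smooth on the closed hemisphere. For $t<0$, it can therefore be written as a finite sum
\begin{equation}\label{formh}
h=\sum_\ell\tau^\sigma(\log\tau)^\ell g_\ell(y),\qquad g_\ell\in\cP.
\end{equation}
Elements of $\cS^\sigma$ vanish to infinite order on $\{t=0,\ X\ne0\}$. Hence
$$\cS^\sigma\subset\cH^\sigma,\qquad\cH^\sigma\cdot\cS^{\sigma'}\subset\cS^{\sigma+\sigma'}.$$
In both scales, a derivative lowers $\sigma$ by one and multiplication by $X_1$ raises it by one.

\begin{lemma}[Smoothness up to $t=0$]\label{lemext}
Let $h$ be of the form \eqref{formh} for $t<0$, and assume $\Box h\in\cH^{\sigma-2}$. Then $h\in\cH^\sigma$.
\end{lemma}

\begin{proof}
For $X_0\neq0$, the truncated cone $\{-1\le t\le0,\ |X-X_0|\le\frac12|X_0|-t\}$ is a compact subset of $\Omega$. On it, $h$ solves a wave equation with a smooth source and smooth data at $t=-1$. By finite speed of propagation, $h$ is smooth on the closed cone. Thus $h\in C^\infty(\Omega)$. By \eqref{formh}, it is annihilated by a power of $t\pa_t+X\cdot\nabla_X-\sigma$.
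\end{proof}

The second equation of \eqref{profile} reads $\Box n_0=\Delta_X(\phi_0^2)$. In particular $n_0\in\cH^{-2}$.

\subsection{Inversion of the linearized operator close to $(P,V)$}

Let
$$H_0=-\Delta_y+V+\omega_0\quad\text{on }L^2(\R^2).$$
Its essential spectrum is $[\omega_0,\infty)$. Since $H_0P=0$ and $P>0$, zero is its lowest eigenvalue and is simple. Hence there are $c,C>0$ such that
\begin{equation}\label{gap}
(H_0f,f)\ge c\|f\|^2-C|(f,P)|^2.
\end{equation}
Let $\cR$ be the inverse of $H_0$ on $P^\perp$, extended by $\cR P=0$. It maps $H^s$ to $H^{s+2}$ for $s\geq 0$. It also preserves the Schwartz class, as one sees by iterating in weighted Sobolev spaces the identity
$$\cR f=(-\Delta+\omega_0)^{-1}\Big(f-\frac{(f,P)}{\|P\|^2}P-V\cR f\Big).$$
Up to sign, the response of the intensity $P^2$ to a variation $\nu$ of the potential is
$$\cT\nu=2P\,\cR(P\nu).$$
The operator $\cT$ maps $\cP$ to the Schwartz class. On functions of $(t,X)$, we let it act in the variable $y$ at fixed $\tau$. It then maps $\cH^\sigma$ to $\cS^\sigma$. The following lemma is proved in Appendix \ref{appinv}.

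\begin{lemma}[Inversion on homogeneous functions]\label{leminv}
Let $\sigma\ge-1$ be an integer. For every real $g\in\cH^{\sigma-2}$, there exists a real $h\in\cH^\sigma$ such that
$$\Box h+\Delta_X(\cT h)=g.$$
\end{lemma}

\subsection{The high order approximate solution}

We look for $u$ in the form $e^{i\theta(t)}\psi$ with
\begin{equation}\label{defpsi}
\theta'=\omega(t),\qquad\psi=e^{ik\vartheta}b^{1/2}\phi(t,X),\qquad b=\Big(\frac{r_0}r\Big)^{d-2}.
\end{equation}
Then $\int|\psi|^2dx=|\Sigma|\int|\phi|^2dX$ and
\begin{equation}\label{conj}
\Delta\psi=e^{ik\vartheta}b^{1/2}(\Delta_X+W)\phi,\qquad W=-\frac{4k^2+(d-2)(d-4)}{4r^2}.
\end{equation}
We want to cancel the three residuals
\begin{align*}
E_S&=i\pa_t\phi+(\Delta_X+W-n-\omega)\phi,\\
E_W&=\pa_t^2n-\Big(\Delta_X+\frac{d-2}r\pa_{X_1}\Big)(n+b|\phi|^2),\\
E_M&=\int|\phi|^2dX-\|P\|^2.
\end{align*}
In the next lemma, $W$, $b$ and $1/r$ are replaced by their Taylor series in $X_1$. The residuals are then formal series in the scales $\cS^\sigma$, $\cH^\sigma$ and $\tau^\sigma\R[\log\tau]$ respectively.

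\begin{lemma}[High order approximate solution]\label{lemformal}
There exist, for $j\geq1$,
$$\phi_j\in\cS^{j-1},\qquad n_j\in\cH^{j-2}\ \text{real},\qquad\omega_j\in\tau^{j-2}\,\R[\log\tau]$$
with the following property. For every $J\geq1$, the residuals of
$$\phi^J=\sum_{0\le j<J}\phi_j,\qquad n^J=\sum_{0\le j<J}n_j,\qquad\omega^J=\frac{\omega_0}{\tau^2}+\sum_{1\le j<J}\omega_j$$
contain only terms of degree at least $J-3$ for $E_S$, $J-4$ for $E_W$, and $J$ for $E_M$.
\end{lemma}

\begin{proof}
For $J=1$ this follows from \eqref{profile}. Assume the claim for some $J\geq1$, and denote the terms of the critical degrees by
$$\tau^{J-3}f(y)\in\cS^{J-3},\qquad g\in\cH^{J-4},\qquad\tau^J\mu.$$
Here $f$ and $\mu$ are polynomials in $\log\tau$, a dependence which we omit.

\step{1} Compatibility. Since $n^J$, $\omega^J$ and $W$ are real, we have the identity of formal series
$$\frac d{dt}E_M=2\im\int E_S\,\overline{\phi^J}\,dX.$$
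The left hand side starts at degree $J-1$. The term of degree $J-2$ on the right is $2\tau^{J-2}\im(f,P)$. Hence
\begin{equation}\label{compat}
\im(f,P)=0.
\end{equation}

\step{2} The correction. We add
$$\phi_J=\tau^{J-1}\varphi(y),\qquad n_J=\tau^{J-2}\nu(y),\qquad\omega_J=\tau^{J-2}\varpi,$$
where $\varphi,\nu,\varpi$ are again polynomials in $\log\tau$. The term $i\pa_t\phi_J$, the products of two corrections, and the new terms involving $W$, $b-1$ or $1/r$ all have degree above the critical ones. The critical terms therefore cancel provided
\begin{gather}
H_0\varphi+(\nu+\varpi)P=f,\qquad2\re(\varphi,P)=-\mu,\label{sys1}\\
\Box n_J-\Delta_X\big(2\tau^{J-2}P\re\varphi\big)=-g.\label{sys2}
\end{gather}
For any real $n_J\in\cH^{J-2}$, we solve \eqref{sys1} by
$$\varpi=\frac{(f-\nu P,P)}{\|P\|^2},\qquad\varphi=\varphi^\flat-\cR(P\nu),\qquad\varphi^\flat=\cR f-\frac{\mu}{2\|P\|^2}P.$$
By \eqref{compat}, $\varpi$ is real, and $\varphi$ has Schwartz coefficients. Equation \eqref{sys2} becomes
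$$\Box n_J+\Delta_X(\cT n_J)=-g+\Delta_X\big(2\tau^{J-2}P\re\varphi^\flat\big)\in\cH^{J-4}.$$
Lemma \ref{leminv} provides a solution.
\end{proof}

We now sum the series and return to $\R^d$.

\begin{lemma}[Localized approximate solution]\label{lemapprox}
There exist smooth functions $\psi(t,x)$, $N(t,x)$ and $\omega(t)$ on $-1\le t<0$ with the following properties. The functions $N$ and $\omega$ are real, and the pair $(\psi,N)$ is $k$-symmetric and supported in a fixed ball.

\noindent\emph{1. Equations}. We have
\begin{equation}\label{eqapp}
\pa_t^2N-\Delta N=\Delta|\psi|^2,\qquad i\pa_t\psi+\Delta\psi-(N+\omega)\psi=e,
\end{equation}
where $\|e\|_{H^s}+\|\pa_te\|_{H^s}=\Oinf$ for every $s$.

\noindent\emph{2. Leading order}. The function $\psi$ has the form \eqref{defpsi}, with $\phi$ supported in $|X|\le r_0/2$. The function $N$ is smooth up to $t=0$ away from $\Sigma$. For all $\alpha,\beta,\ell$,
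\begin{equation}\label{leading}
\begin{aligned}
|\pa_{t,X}^\alpha(\phi-\phi_0)|&\lesssim\tau^{-\frac12-|\alpha|}\la y\ra^{-\beta},\\
|\pa_{t,X}^\alpha(N-n_0)|&\lesssim R^{-\frac32-|\alpha|}\quad\text{for }|X|\le\tfrac34r_0,\\
|\pa_t^\ell(\omega-\omega_0\tau^{-2})|&\lesssim\tau^{-\frac32-\ell}.
\end{aligned}
\end{equation}
In particular
\begin{equation}\label{bounds}
\tau\|\pa^\alpha_{t,x}\psi\|_{L^\infty}+\|\pa^\alpha_{t,x}\psi\|_{L^2}+\tau^2\|\pa^\alpha_{t,x}(N+\omega)\|_{L^\infty}\lesssim\tau^{-|\alpha|}.
\end{equation}
\end{lemma}

\begin{proof}
\step{1} Summation. We use Borel's argument. Multiply $\phi_j$ and $\omega_j$ by $\chi(\tau/\delta_j)$, and $n_j$ by $\chi(R/\delta_j)$, where $\delta_j\downarrow0$ fast enough, and sum over $j\geq1$. Adding the leading terms gives $\hat\phi$, $\hat n\in C^\infty(\Omega)$ and $\omega$. For all $J\geq1$ and all $\alpha,\beta,\ell$, they satisfy on bounded sets
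\begin{equation}\label{borel}
\begin{gathered}
|\pa^\alpha(\hat\phi-\phi^J)|\lesssim\tau^{J-\frac32-|\alpha|}\la y\ra^{-\beta},\qquad|\pa^\alpha(\hat n-n^J)|\lesssim R^{J-\frac52-|\alpha|},\\
|\pa_t^\ell(\omega-\omega^J)|\lesssim\tau^{J-\frac52-\ell}.
\end{gathered}
\end{equation}
The half power absorbs the logarithms. We combine \eqref{borel} with Lemma \ref{lemformal} and with Taylor's formula for $W$, $b$ and $1/r$, recalling that $R=\tau\la y\ra$. On $|X|\le r_0/2$, the actual residuals of $(\hat\phi,\hat n,\omega)$ then satisfy, for every $J$,
\begin{equation}\label{resid}
|\pa^\alpha E_S|\lesssim\tau^{J-\frac72-|\alpha|}\la y\ra^{-\beta},\qquad|\pa^\alpha E_W|\lesssim R^{J-\frac92-|\alpha|}.
\end{equation}

\step{2} Localization. Let $\phi=\chi(4|X|/r_0)\hat\phi$ and $\tilde N=\chi(4|X|/r_0)\hat n$, and define $\psi$ by \eqref{defpsi}. These are smooth functions on $\R^d$ for $t<0$. On $r_0/4\le|X|\le r_0/2$, all derivatives of $\hat\phi$ are $\Oinf$, and $\hat n$ is smooth up to $t=0$. Hence by \eqref{resid}, all derivatives of $i\pa_t\psi+\Delta\psi-(\tilde N+\omega)\psi$ are $\Oinf$. Moreover
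$$\tilde g=\pa_t^2\tilde N-\Delta\tilde N-\Delta|\psi|^2$$
extends to a smooth compactly supported function on $[-1,0]\times\R^d$, which vanishes to infinite order on $\{0\}\times\Sigma$.

\step{3} Exact wave equation. Let $N^\sharp$ solve
$$\pa_t^2N^\sharp-\Delta N^\sharp=-\tilde g,\qquad N^\sharp(0)=\pa_tN^\sharp(0)=0.$$
It is smooth and compactly supported on $[-1,0]\times\R^d$, and depends only on $(t,r,x_d)$. Each $\pa_t^\ell N^\sharp(0,\cdot)$ is a combination of derivatives of $\tilde g$ at $t=0$. So $N^\sharp$ also vanishes to infinite order on $\{0\}\times\Sigma$. Since $\phi$ decays rapidly in $y$, all derivatives of $N^\sharp\psi$ are $\Oinf$. Then $N=\tilde N+N^\sharp$ satisfies \eqref{eqapp}. The bounds \eqref{leading} follow from \eqref{borel} with $J=1$, and they imply \eqref{bounds}.
\end{proof}

\section{The bootstrap argument}

\subsection{Setting of the bootstrap}

We use the following consequence of the Cauchy theory of \cite{GTV}. For every integer $s\geq d$, system \eqref{Z} is locally well posed for $(u,n,\pa_tn)\in H^{s+1}\times H^s\times H^{s-1}$, in both time directions. The solution can be continued as long as this norm stays bounded.

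Let $\theta$ be a primitive of $\omega$ and let $U=e^{i\theta}\psi$. By \eqref{eqapp},
$$i\pa_tU+\Delta U-NU=\tilde e,\qquad\tilde e=e^{i\theta}e,$$
and $\tilde e$, $\pa_t\tilde e$ are $\Oinf$ in every $H^s$. Given $t_*<0$, let $(u,n)$ be the $k$-symmetric solution of \eqref{Z} with
$$(u,n,\pa_tn)(t_*)=(U,N,\pa_tN)(t_*).$$
We follow it backwards in time. Set
$$h=u-U,\qquad m=n-N,\qquad\varrho=|u|^2-|U|^2,\qquad w(t)=-\nabla\int_{t_*}^t(m+\varrho)\,dt'.$$
Then
\begin{gather}
i\pa_th+\Delta h=(N+m)h+mU-\tilde e,\label{eqh}\\
\pa_tm=-\dv w,\qquad\pa_tw=-\nabla(m+\varrho).\label{eqm}
\end{gather}
Since $w$ is a gradient with divergence $-\pa_tm$, it has the same Sobolev regularity as $m$. We measure the remainder by
$$D_s(t)=\|h\|_{H^{s+1}}+\|m\|_{H^s}+\|w\|_{H^s}.$$

\begin{proposition}[Bootstrap]\label{propboot}
There exists $t_0\in(-1,0)$ such that, for every $t_*\in(t_0,0)$, the solution exists and is smooth on $[t_0,t_*]$. On this interval, for all $s$ and $J$,
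\begin{equation}\label{unif}
D_s(t)\le C_{s,J}\,\tau^J,
\end{equation}
with $C_{s,J}$ independent of $t_*$.
\end{proposition}

In the next three subsections we work on an interval $[t_1,t_*]\subset[t_0,0)$, with $|t_0|$ small, on which
\begin{equation}\label{boot}
D_d(t)\le\tau^2.
\end{equation}
All constants, including those in $\Oinf$, are independent of $t_1$ and $t_*$. We shall use the following form of Gronwall's lemma on $[t_1,t_*]$:
\begin{equation}\label{gronwall}
|\mathcal F'|\le\frac C\tau|\mathcal F|+\Oinf\ \text{ and }\ \mathcal F(t_*)=O(|t_*|^\infty)\quad\Longrightarrow\quad\mathcal F=\Oinf.
\end{equation}
Indeed, with $\tau_*=|t_*|\le\tau$ and any $J\geq C$,
$$|\mathcal F(t)|\lesssim_J\Big(\frac\tau{\tau_*}\Big)^C\tau_*^J+\int_{\tau_*}^\tau\Big(\frac\tau{\tau'}\Big)^C(\tau')^Jd\tau'\lesssim\tau^J.$$

\subsection{Modulation equation}

Only the phase is modulated. By \eqref{leading} and \eqref{boot},
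$$(u,U)=\|\psi\|^2+O(\tau^2),\qquad\|\psi\|^2\to|\Sigma|\,\|P\|^2>0.$$
We may thus define $\gamma(t)=\arg(u,U)=O(\tau^2)$ and write
$$u=e^{i(\theta+\gamma)}\xi,\qquad\xi=\psi+v.$$
Then $\gamma(t_*)=0$, $v(t_*)=0$, and
\begin{equation}\label{smallv}
\im(v,\psi)=0,\qquad\|v\|\lesssim\tau^2,\qquad\|v\|_{L^\infty}\lesssim\tau.
\end{equation}
With $H=-\Delta+N+\omega$, we have $i\pa_t\psi=H\psi+e$ and
\begin{equation}\label{eqv}
i\pa_tv=Hv+m\xi+\gamma'\xi-e,\qquad\varrho=2\re(\bar\psi v)+|v|^2.
\end{equation}

\begin{lemma}[Modulation equation]\label{lemmod}
We have
\begin{gather}
|(v,\psi)|\le\tfrac12\|v\|^2+\Oinf,\label{mass}\\
|\gamma'|\lesssim\tau^{-1}(\|v\|+\|m\|)+\Oinf.\label{gamma}
\end{gather}
\end{lemma}

\begin{proof}
Conservation of mass gives $\|\xi(t)\|=\|\psi(t_*)\|$. On the other hand
\begin{equation}\label{masspsi}
\frac d{dt}\|\psi\|^2=2\im(e,\psi)=\Oinf.
\end{equation}
Hence $2\re(v,\psi)+\|v\|^2=\Oinf$. Together with \eqref{smallv}, this proves \eqref{mass}.

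Next we differentiate $\im(v,\psi)=0$ and use \eqref{eqv}:
$$\gamma'\re(\xi,\psi)=\im(v,\pa_t\psi)-\re(v,H\psi)-\re(m\xi,\psi)+\re(e,\psi).$$
The coefficient $\re(\xi,\psi)$ is bounded from below. By \eqref{bounds} and the equation $H\psi=i\pa_t\psi-e$,
$$\|\pa_t\psi\|+\|H\psi\|+\|\psi\|_{L^\infty}\lesssim\tau^{-1}.$$
This gives \eqref{gamma}.
\end{proof}

\subsection{Energy bound}

Let
$$\cN^2=\|\nabla v\|^2+\tau^{-2}\|v\|^2+\|m\|^2+\|w\|^2.$$
We introduce the linearized energy and a correction:
\begin{align*}
\mathcal E&=(Hv,v)+\int m\varrho+\frac12\|m\|^2+\frac12\|w\|^2,\\
\mathcal G&=(Bm,m),\qquad B=(1-\tau^2\Delta)^{-1}.
\end{align*}

\begin{lemma}[Lyapunov control of the energy norm]\label{lemenergy}
For a large enough constant $K$, the functional $\mathcal F=\mathcal E+K\mathcal G$ satisfies
\begin{equation}\label{lyap}
\cN^2\lesssim|\mathcal F|+\Oinf,\qquad|\mathcal F'|\lesssim\tau^{-1}\cN^2+\Oinf.
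\end{equation}
Consequently $D_0=\Oinf$.
\end{lemma}

\begin{proof}
\step{1} Coercivity. By Lemma \ref{lemcoer} of Appendix \ref{appcoer}, \eqref{mass} and \eqref{smallv}, we have for $|t_0|$ small
$$(Hv,v)\ge c\big(\|\nabla v\|^2+\tau^{-2}\|v\|^2\big)-\Oinf.$$
For the coupling term we use \eqref{bounds}:
\begin{align*}
\Big|\int m\re(\bar\psi v)\Big|&\le\mathcal G^{1/2}\big(\|\bar\psi v\|^2+\tau^2\|\nabla(\bar\psi v)\|^2\big)^{1/2}\\
&\lesssim\mathcal G^{1/2}\big(\tau^{-1}\|v\|+\|\nabla v\|\big).
\end{align*}
The cubic term satisfies $|\int m|v|^2|\le\|v\|_{L^\infty}\|m\|\,\|v\|\lesssim\tau^2\cN^2$. Young's inequality gives the first bound in \eqref{lyap} once $K$ is large.

\step{2} Derivative of $\mathcal E$. By \eqref{eqm},
$$\frac12\frac d{dt}\big(\|m\|^2+\|w\|^2\big)=-\int\varrho\,\pa_tm.$$
Also $\pa_t\varrho=2\re(\bar\xi\pa_tv)+2\re(\bar v\pa_t\psi)$. Therefore
$$\mathcal E'=\int\pa_t(N+\omega)|v|^2+2\re(mv,\pa_t\psi)+2\re(Hv+m\xi,\pa_tv).$$
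By \eqref{bounds}, the first two terms are bounded by
$$C\big(\tau^{-3}\|v\|^2+\tau^{-2}\|m\|\,\|v\|\big)\lesssim\tau^{-1}\cN^2.$$
In the third term we substitute $Hv+m\xi=i\pa_tv-\gamma'\xi+e$ and obtain
$$-2\gamma'\re(\xi,\pa_tv)+2\re(e,\pa_tv).$$
By \eqref{eqv}, \eqref{boot} and \eqref{gamma}, $\|\pa_tv\|$ is bounded by a fixed negative power of $\tau$. So the term with $e$ is $\Oinf$. Since $\|\xi\|$ is constant, \eqref{masspsi} gives
$$\re(\xi,\pa_tv)=-\re(\xi,\pa_t\psi)=-\re(v,\pa_t\psi)+\Oinf=O(\cN)+\Oinf.$$
By \eqref{gamma}, $|\gamma'|\lesssim\tau^{-1}\cN+\Oinf$. Hence $|\mathcal E'|\lesssim\tau^{-1}\cN^2+\Oinf$.

\step{3} Derivative of $\mathcal G$. The Fourier multipliers $\nabla B$ and $\pa_tB$ have norm $O(\tau^{-1})$ on $L^2$. Thus
$$|\mathcal G'|=\big|2(\nabla Bm,w)+((\pa_tB)m,m)\big|\lesssim\tau^{-1}\cN^2,$$
and \eqref{lyap} is proved.

\step{4} Integration. Since $\mathcal F(t_*)=0$, \eqref{gronwall} gives $\cN=\Oinf$. Integrating \eqref{gamma} from $t_*$ gives $\gamma=\Oinf$. Finally
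$$h=e^{i\theta}\big((e^{i\gamma}-1)\psi+e^{i\gamma}v\big),$$
so $D_0=\Oinf$.
\end{proof}

\subsection{Higher Sobolev bounds}

Following Ozawa and Tsutsumi \cite{OT}, we avoid the loss of a derivative by estimating $\pa_th$ in place of $\Delta h$. At top order, the two equations are then coupled only through $\|U\|_{L^\infty}\lesssim\tau^{-1}$.

\begin{lemma}[Control of higher Sobolev norms]\label{lemhigh}
Let $s\geq d$ be an integer. Assume that $D_s$ is finite and continuous on $[t_1,t_*]$, and that $D_{s-1}\lesssim1$ there. Then $D_s=\Oinf$.
\end{lemma}

\begin{proof}
Let $F=\pa_th$ and
$$Y^2=\|F\|_{H^{s-1}}^2+\|m\|_{H^s}^2+\|w\|_{H^s}^2.$$
We write ${\rm Err}$ for any quantity bounded by $C\tau^{-M}D_{s-1}+\Oinf$, where $M=M(s)$. We use that $H^{s-1}$ is an algebra contained in $L^\infty$. We also use that the derivatives of $U$ and $N$ are bounded by negative powers of $\tau$.

\step{1} Lower order terms. By \eqref{eqh}, $\|F-i\Delta h\|_{H^{s-1}}={\rm Err}$. Hence
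\begin{equation}\label{ell}
\|F\|_{H^{s-2}}={\rm Err},\qquad D_s\lesssim Y+{\rm Err}.
\end{equation}
By interpolation and Lemma \ref{lemenergy}, for every $\delta>0$,
$$\tau^{-M}D_{s-1}\le\delta D_s+C_\delta\tau^{-Ms}D_0=\delta D_s+\Oinf.$$
Taking $\delta$ small in \eqref{ell}, we obtain
\begin{equation}\label{absorb}
D_s+{\rm Err}\lesssim Y+\Oinf.
\end{equation}

\step{2} The Schr\"odinger part. Differentiating \eqref{eqh} in time gives
$$i\pa_tF+\Delta F=NF+mF+h\,\pa_tN+h\,\pa_tm+U\pa_tm+m\,\pa_tU-\pa_t\tilde e.$$
The right hand side is continuous in time with values in $H^{s-1}$, so the $H^{s-1}$ energy identity holds. Since $N$ is real, the term $NF$ contributes only through the commutators $[\pa^\alpha,N]F$ with $|\alpha|\le s-1$. By \eqref{ell}, their $L^2$ norms are ${\rm Err}$. For the other terms we use $\pa_tm=-\dv w$:
\begin{align*}
\|mF\|_{H^{s-1}}+\|h\,\pa_tm\|_{H^{s-1}}&\lesssim D_{s-1}Y\lesssim Y,\\
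\|U\pa_tm\|_{H^{s-1}}&\lesssim\|U\|_{L^\infty}\|w\|_{H^s}+{\rm Err}\lesssim\tau^{-1}Y+{\rm Err},\\
\|h\,\pa_tN+m\,\pa_tU-\pa_t\tilde e\|_{H^{s-1}}&={\rm Err}.
\end{align*}

\step{3} The wave part. The system \eqref{eqm} is skew symmetric, with source $-\nabla\varrho$, and $\varrho=2\re(\bar Uh)+|h|^2$. By the Leibniz rule and the tame product estimate,
$$\|\nabla\varrho\|_{H^s}\lesssim\big(\|U\|_{L^\infty}+\|h\|_{L^\infty}\big)\|h\|_{H^{s+1}}+{\rm Err}\lesssim\tau^{-1}D_s+{\rm Err}.$$

\step{4} Integration. Steps 2 and 3 together with \eqref{absorb} give
$$\Big|\frac d{dt}Y^2\Big|\lesssim\tau^{-1}Y^2+\Oinf.$$
At time $t_*$ we have $m=0$, $w=0$ and $F=i\tilde e$. Thus $Y=\Oinf$ by \eqref{gronwall}, and $D_s=\Oinf$ by \eqref{absorb}.
\end{proof}

\subsection{Conclusion}

\begin{proof}[Proof of Proposition \ref{propboot}]
Since $D_d(t_*)=0$, the bound \eqref{boot} holds near $t_*$. On any interval $[t_1,t_*]$ where it holds, Lemma \ref{lemhigh} with $s=d$ gives $D_d\le C\tau^3$, with $C$ independent of $t_1$ and $t_*$. For $|t_0|$ small this improves \eqref{boot} to $D_d\le\frac12\tau^2$. By continuity and the continuation criterion, the solution exists on $[t_0,t_*]$ and satisfies \eqref{boot} there.

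We now argue by induction on $s>d$, with $t_0$ fixed. Lemma \ref{lemhigh} bounds $D_s$ on any subinterval $[t_1,t_*]$ on which the solution has this regularity. The regularity therefore persists on all of $[t_0,t_*]$, and \eqref{unif} holds.
\end{proof}

\begin{proof}[Proof of Theorem \ref{main}]
Take a sequence $t_*\uparrow0$. By \eqref{unif} and the equations \eqref{eqh}, \eqref{eqm}, the functions $(h,m,w)$ and their time derivatives are bounded in every $H^s$, uniformly on compact subintervals of $[t_0,0)$. By the Arzel\`a--Ascoli theorem, a subsequence converges locally uniformly with all its derivatives. The limit gives a $k$-symmetric solution $(u,n)$ of \eqref{Z} on $[t_0,0)$, continuous in every $H^s$, with
\begin{equation}\label{final}
\|u-U\|_{H^s}+\|n-N\|_{H^s}+\|w\|_{H^s}=\Oinf\quad\text{for all }s.
\end{equation}
We have $\pa_tn=\pa_tN-\dv w$. Since $\pa_tN(t)\in C_c^\infty(\R^d)\subset\dot H^{-1}$ for $d\geq3$, the energy is finite.

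The asymptotics \eqref{asympt}, the value of the mass and the behaviour away from $\Sigma$ follow from \eqref{final} and part 2 of Lemma \ref{lemapprox}. So does \eqref{rates}, using $\int_{\R^2}R^{-3}dX\lesssim\tau^{-1}$ for the second limit. It remains to translate time by $T=|t_0|$.
\end{proof}

\begin{proof}[Proof of Corollary \ref{corvect}]
Let $(u,n)$ be given by Theorem \ref{main} with $d=3$ and $k=1$, and write $u=e^{i\vartheta}f(t,r,x_3)$. The reflected function $\check u=u(t,x_1,-x_2,x_3)=e^{-i\vartheta}f$ solves the Schr\"odinger equation with the same potential $n$. Hence so does the $H^\infty$ vector field
$$\tilde E=\Big(-\frac{u-\check u}{2i},\ \frac{u+\check u}2,\ 0\Big)=f\,(-\sin\vartheta,\cos\vartheta,0).$$
It satisfies $|\tilde E|=|u|$ and $\dv\tilde E=0$. On divergence free fields, $\nabla\dv-\alpha\curl\curl=\alpha\Delta$. Therefore
$$\Big(\alpha^{-1/2}\tilde E\big(\tfrac t\alpha,\tfrac x\alpha\big),\ \alpha^{-1}n\big(\tfrac t\alpha,\tfrac x\alpha\big)\Big)$$
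solves \eqref{ZV}, and it blows up at time $\alpha T$.
\end{proof}

\appendix

\section{Coercivity estimate}\label{appcoer}

\begin{lemma}\label{lemcoer}
There exist $c,C>0$ such that the following holds for $\tau$ small. If $v\in H^1(\R^d)$ and $e^{-ik\vartheta}v$ depends only on $(r,x_d)$, then
$$(Hv,v)\ge c\big(\|\nabla v\|^2+\tau^{-2}\|v\|^2\big)-C\tau^{-2}|(v,\psi)|^2.$$
\end{lemma}

\begin{proof}
Choose smooth functions $\chi_1,\chi_2$ of $|X|$ with $\chi_1^2+\chi_2^2=1$, where $\chi_1=1$ for $|X|\le r_0/2$ and $\chi_1=0$ for $|X|\geq3r_0/4$. With $v_i=\chi_iv$, the localization formula gives
$$(Hv,v)=(Hv_1,v_1)+(Hv_2,v_2)+O(\|v\|^2).$$
On the support of $\chi_2$ the function $N$ is bounded, so $(Hv_2,v_2)\geq\frac12\omega_0\tau^{-2}\|v_2\|^2$.

Write $v_1=e^{ik\vartheta}b^{1/2}\tau^{-1}f(y)$, so that $\|v_1\|^2=|\Sigma|\,\|f\|^2$. By \eqref{leading}, on the support of $\chi_1$,
$$\tau^2(N+\omega-W)=V(y)+\omega_0+O(\tau^{1/2}).$$
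Using \eqref{conj} and \eqref{gap}, we get
$$\tau^2(Hv_1,v_1)\geq|\Sigma|\Big[\big(c-C\tau^{1/2}\big)\|f\|^2-C|(f,P)|^2\Big].$$
Again by \eqref{leading}, $(v,\psi)=(v_1,\psi)=|\Sigma|(f,P)+O(\tau^{1/2}\|f\|)$. For $\tau$ small, these bounds give
$$(Hv,v)\geq c\tau^{-2}\|v\|^2-C\tau^{-2}|(v,\psi)|^2.$$
We conclude by adding a small multiple of the inequality $(Hv,v)\geq\|\nabla v\|^2-C\tau^{-2}\|v\|^2$, which follows from \eqref{bounds}.
\end{proof}

\section{Proof of Lemma \ref{leminv}}\label{appinv}

We let the degree of homogeneity be a complex parameter $z$. Fix an integer $s>\sigma+5$ and set $J=s-3$. In this appendix all function spaces are on $\R^2$.

\step{1} The free wave operator. For $f\in\cP$ or $f\in H^{s-2}$, let $\Theta(\zeta,y)$, $0\le\zeta\le1$, solve
$$\pa_\zeta^2\Theta=\Delta\Theta,\qquad\Theta(0)=0,\qquad\pa_\zeta\Theta(0)=f.$$
For $\re z<0$, define
\begin{equation}\label{defG}
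G(z)f(y)=\int_0^1\epsilon^{-z-1}\Theta(1-\epsilon,\epsilon y)\,d\epsilon.
\end{equation}
The substitution $\epsilon=\tau/\mu$ gives
$$\tau^z(G(z)f)(X/\tau)=\int_\tau^\infty\mu^{z-1}\Theta\Big(1-\frac\tau\mu,\frac X\mu\Big)d\mu.$$
This is Duhamel's formula. Differentiating it, we find for $f\in\cP$
\begin{equation}\label{eqG}
\Box\big[\tau^z(G(z)f)(y)\big]=\tau^{z-2}f(y).
\end{equation}

\step{2} Meromorphic continuation. We Taylor expand at $\epsilon=0$:
$$\Theta(1-\epsilon,\epsilon y)=\sum_{j<J}\epsilon^j\Theta_j(y)+\tilde\Theta(\epsilon,y),$$
where $\Theta_j$ is a polynomial of degree at most $j$. Then
\begin{equation}\label{cont}
G(z)f=\sum_{j<J}\frac{\Theta_j}{j-z}+\int_0^1\epsilon^{-z-1}\tilde\Theta(\epsilon,\cdot)\,d\epsilon.
\end{equation}

Suppose first that $f\in\cP$. By Poisson's formula, each derivative of $\Theta$ grows at most polynomially, so \eqref{cont} may be used with any $J$. It continues $G(z)f$ meromorphically to $\mathbb C$, with values in $\cP$. The bounds are locally uniform away from the poles $z=0,1,2,\dots$, and \eqref{eqG} persists by analyticity.

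Suppose now that $f\in H^{s-2}$. Then $\|\pa_\zeta^j\Theta\|_{H^{s-1-j}}\lesssim\|f\|_{H^{s-2}}$. Since $H^2\subset L^\infty$, the function $\Theta$ is bounded in $C^J([0,1]\times\R^2)$. By Taylor's formula,
$$|\pa_y^\alpha\tilde\Theta|\lesssim\epsilon^J\la y\ra^J\|f\|_{H^{s-2}}\quad\text{for }|\alpha|\le J.$$
For $J<|\alpha|\le s-1$ the polynomials drop out, and scaling gives
$$\|\pa_y^\alpha\tilde\Theta\|_{L^2}\lesssim\epsilon^{|\alpha|-1}\|f\|_{H^{s-2}}\le\epsilon^J\|f\|_{H^{s-2}}.$$
Hence \eqref{cont} defines on $\{\re z<J\}$ a meromorphic family of bounded operators
$$G(z):H^{s-2}\to\la y\ra^{J+2}H^{s-1}.$$
Its poles are simple and have finite rank residues.

\step{3} The Fredholm alternative. Let
$$\mathcal K(z)=\cT G(z)\Delta=2P\,\cR\,P\,G(z)\Delta.$$
By step 2, $\cR\,P\,G(z)\Delta$ maps $H^s$ to $H^{s+1}$. Multiplication by $P$ is compact from $H^{s+1}$ to $H^s$. So $\mathcal K(z)$ is a meromorphic family of compact operators on $H^s$, with finite rank residues.

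For real $z<-1$, we insert $\|\Theta(1-\epsilon,\epsilon\,\cdot)\|_{H^{s-1}}\lesssim\epsilon^{-1}\|f\|_{H^{s-2}}$ in \eqref{defG} and obtain
$$\|\mathcal K(z)\|_{H^s\to H^s}\lesssim\frac1{|z|-1}.$$
Thus $I+\mathcal K(z)$ is invertible for $z$ very negative. The meromorphic Fredholm theorem \cite[Theorem XIII.13]{RSi} states that for such a family on a connected open set, invertibility at one point implies that the inverse is meromorphic. Hence $(I+\mathcal K(z))^{-1}$ is meromorphic on $\{\re z<J\}$.

Given $f\in\cP$, we set
$$\rho(z)=(I+\mathcal K(z))^{-1}\cT G(z)f,\qquad\nu(z)=G(z)\big(f-\Delta\rho(z)\big).$$
Then $\cT\nu(z)=\rho(z)$, and $\nu$ is meromorphic with values in a polynomially weighted $L^2$ space. Let $\Gamma$ be a small circle around $\sigma$ which meets no pole of these families and encloses none other than $\sigma$.

The function $\cT G(z)f$ is Schwartz. By step 2 applied with a larger $s$, $\mathcal K(z)$ maps $H^{s'}$ to $H^{s'+1}$ for every integer $s'\geq s$. Iterating the identity $\rho=\cT Gf-\mathcal K\rho$, we see that $\rho(z)$ is bounded in every $H^{s'}$, uniformly on $\Gamma$. Hence $\nu(z)\in\cP$ with uniform bounds on $\Gamma$. By \eqref{eqG},
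\begin{equation}\label{eqnu}
(\Box+\Delta_X\cT)\big[\tau^z\nu(z)(y)\big]=\tau^{z-2}f(y),\qquad z\in\Gamma.
\end{equation}

\step{4} Conclusion. By \eqref{formh}, we may write $g=\sum_\ell\tau^{\sigma-2}(\log\tau)^\ell g_\ell(y)$ with $g_\ell\in\cP$. Let $\nu_\ell(z)$ be the family of step 3 for $f=g_\ell$, and set
$$h=\sum_\ell\frac{\ell!}{2\pi i}\oint_\Gamma\frac{\tau^z\,\nu_\ell(z)(y)}{(z-\sigma)^{\ell+1}}\,dz.$$
By \eqref{eqnu} and Cauchy's formula, $\Box h+\Delta_X(\cT h)=g$ for $t<0$.

Each $\nu_\ell$ has at most a pole of finite order at $\sigma$. Its Laurent coefficients are integrals over $\Gamma$, so they belong to $\cP$. Therefore $h$ has the form \eqref{formh}. It follows that $\cT h\in\cS^\sigma$, and so
$$\Box h=g-\Delta_X(\cT h)\in\cH^{\sigma-2}.$$
Lemma \ref{lemext} gives $h\in\cH^\sigma$. Since $\Box$ and $\cT$ are real operators, we may replace $h$ by its real part. \qed

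\begin{thebibliography}{99}

\bibitem{CCS} J. Colliander, M. Czubak, C. Sulem, \emph{Lower bound for the rate of blow-up of singular solutions of the Zakharov system in $\R^3$}, J. Hyperbolic Differ. Equ. 10 (2013).

\bibitem{CMR} C. Collot, F. Merle, P. Rapha\"el, \emph{On strongly anisotropic type II blow up}, arXiv:1709.04941.

\bibitem{GLM} T.-E. Ghoul, J. Liu, N. Masmoudi, \emph{Asymptotic stability of self-similar blow-up for the two-dimensional Zakharov system}, arXiv:2611.16731.

\bibitem{GTV} J. Ginibre, Y. Tsutsumi, G. Velo, \emph{On the Cauchy problem for the Zakharov system}, J. Funct. Anal. 151 (1997), 384--436.

\bibitem{GM} L. Glangetas, F. Merle, \emph{Existence of self-similar blow-up solutions for Zakharov equation in dimension two. Part I}, Comm. Math. Phys. 160 (1994), 173--215.

\bibitem{GNW} Z. Guo, K. Nakanishi, S. Wang, \emph{Global dynamics below the ground state energy for the Zakharov system in the 3D radial case}, Adv. Math. 238 (2013).

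\bibitem{HR} J. Holmer, S. Roudenko, \emph{A class of solutions to the 3D cubic nonlinear Schr\"odinger equation that blows up on a circle}, Appl. Math. Res. Express (2011).

\bibitem{KM} N. Kishimoto, M. Maeda, \emph{Construction of blow-up solutions for Zakharov system on $\mathbb T^2$}, Ann. Inst. H. Poincar\'e Anal. Non Lin\'eaire 30 (2013).

\bibitem{KS} J. Krieger, T. Schmid, \emph{Finite time blow up for the energy critical Zakharov system, I and II}, preprints (2024).

\bibitem{LPSSW} M. Landman, G. Papanicolaou, C. Sulem, P.-L. Sulem, X. P. Wang, \emph{Stability of isotropic self-similar dynamics for scalar-wave collapse}, Phys. Rev. A 46 (1992).

\bibitem{LRSS} N. Leopold, S. Rademacher, B. Schlein, R. Seiringer, \emph{The Landau--Pekar equations: adiabatic theorem and accuracy}, Anal. PDE 14 (2021).

\bibitem{Ma1} V. Masselin, \emph{A result on the blow-up rate for the Zakharov system in dimension 3}, SIAM J. Math. Anal. 33 (2001).

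\bibitem{Ma2} V. Masselin, \emph{Existence of a solution for a system related to the singularity for the 3D Zakharov system}, Adv. Differential Equations 6 (2001).

\bibitem{Me0} F. Merle, \emph{Construction of solutions with exactly $k$ blow-up points for the Schr\"odinger equation with critical nonlinearity}, Comm. Math. Phys. 129 (1990), 223--240.

\bibitem{Me1} F. Merle, \emph{Blow-up results of virial type for Zakharov equations}, Comm. Math. Phys. 175 (1996), 433--455.

\bibitem{Me2} F. Merle, \emph{Lower bounds for the blowup rate of solutions of the Zakharov equation in dimension two}, Comm. Pure Appl. Math. 49 (1996).

\bibitem{MRSring} F. Merle, P. Rapha\"el, J. Szeftel, \emph{On collapsing ring blow-up solutions to the mass supercritical nonlinear Schr\"odinger equation}, Duke Math. J. 163 (2014).

\bibitem{MRS} F. Merle, P. Rapha\"el, J. Szeftel, \emph{On strongly anisotropic type I blow up}, arXiv preprint (2017); Int. Math. Res. Not. (2020).

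\bibitem{OT} T. Ozawa, Y. Tsutsumi, \emph{Existence and smoothing effect of solutions for the Zakharov equations}, Publ. Res. Inst. Math. Sci. 28 (1992).

\bibitem{Ra} P. Rapha\"el, \emph{Existence and stability of a solution blowing up on a sphere for an $L^2$-supercritical nonlinear Schr\"odinger equation}, Duke Math. J. 134 (2006).

\bibitem{RS} P. Rapha\"el, J. Szeftel, \emph{Standing ring blow up solutions to the $N$-dimensional quintic nonlinear Schr\"odinger equation}, Comm. Math. Phys. 290 (2009).

\bibitem{RSi} M. Reed, B. Simon, \emph{Methods of Modern Mathematical Physics IV: Analysis of Operators}, Academic Press, 1978.

\bibitem{SS} C. Sulem, P.-L. Sulem, \emph{The Nonlinear Schr\"odinger Equation: Self-Focusing and Wave Collapse}, Springer, 1999.

\bibitem{Za} V. E. Zakharov, \emph{Collapse of Langmuir waves}, Sov. Phys. JETP 35 (1972), 908--914.

\bibitem{Zw} I. Zwiers, \emph{Standing ring blowup solutions for cubic nonlinear Schr\"odinger equations}, Anal. PDE 4 (2011).

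\end{thebibliography}

\end{document}
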